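\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\KK}{\mathbf K}
\newcommand{\kk}{\mathbf k}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\step}[1]{\par\medskip\noindent$\bullet$ {\it #1 step.}}

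\begin{document}

\title[Infinite characters on linear groups]{Infinite characters on linear groups, and a non amenable group without infinite characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable non amenable linear group, over any field. We show that every factor of type $I_\infty$ or $II_\infty$ with separable predual is generated by a continuum of traceable representations of $G$, none of which weakly contains another. The same holds for acylindrically hyperbolic groups. This answers Bekka's question on characters of type $II_\infty$ of $\GL_n(\QQ)$ and Boutonnet's question on cocompact lattices, and settles Rosenberg's question on $\GL_n(\KK)$ for all countable fields $\KK$ and all $n\geq 2$. Non amenability alone is not sufficient: we construct a countable simple group which contains a non abelian free group and has no infinite character.
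\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group and $C^*(G)$ its maximal $C^*$-algebra. All group representations on Hilbert spaces will be unitary. Suppose that a representation $\pi$ of $G$ generates a factor $\M=\pi(G)''$. One calls $\pi$ \textbf{traceable} if $\M$ has a faithful normal semi-finite trace $\tau$ such that $0<\tau(\pi(x))<\infty$ for some positive $x\in C^*(G)$. The traces $\tau\circ\pi$ obtained in this way, taken up to a positive scalar, are the \textbf{characters} of $G$ (see Chapters 6 and 17 in \cite{Dix}). A character is \textbf{infinite} if $\tau(1)=\infty$. It is then of type $I_\infty$ or $II_\infty$, according to the type of $\M$. The characters of type $I_\infty$ correspond to the infinite dimensional irreducible representations of $C^*(G)$ whose image contains the compact operators.

Rosenberg \cite{Ros} proved that $\GL_n(\KK)$ has no infinite character when $\KK$ is algebraic over a finite field, and asked what happens for other fields. The following results have been obtained since.
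\begin{itemize}
\item Bekka \cite{Bek} found characters of type $I_\infty$ on $\GL_n(R)$ and $\SL_n(R)$, when $n\geq3$ and $R$ is a countable integral domain for which these groups are not amenable. He also found them on certain groups acting on trees, including $\GL_2(\KK)$ for a global field $\KK$. He asked whether $\GL_n(\QQ)$ has a character of type $II_\infty$ (\cite[Remark 5]{Bek}).
\item Bekka and Kalantar \cite{BeK} say that a subgroup $H$ of $G$ has the \textbf{spectral gap property} if there is no $H$-invariant mean on $(G/H)\setminus\{H\}$. They proved that the representation of $G$ on $\ell^2(G/H)$ is then traceable.
\item Boutonnet \cite{Bou} constructed uncountably many characters of type $II_\infty$ on $\SL_n(\ZZ)$ for $n\geq2$. He did the same for every group with a proper, non amenable, virtually free subgroup $H$ such that $H\cap gHg^{-1}$ is amenable for $g\notin H$. He left open the cases of $\GL_n(\QQ)$ and of cocompact lattices in higher rank.
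\end{itemize}

Our first result covers all non amenable linear groups, and allows the factor to be prescribed. A group is \emph{linear} if it embeds in $\GL_d(\KK)$ for some $d$ and some field $\KK$; it need not be finitely generated. For acylindrically hyperbolic groups, see \cite{Osi}. We write $\K(\ell^2)$ for the algebra of compact operators on $\ell^2$.

\begin{theorem}\label{Theo-Main}
Let $G$ be a countable group which is
\begin{itemize}
\item[(a)] either linear and non amenable, or
\item[(b)] acylindrically hyperbolic.
\end{itemize}
Let $A\subset\B(\HH)$ be a separable $C^*$-algebra containing the identity of a separable Hilbert space $\HH\neq0$. There is a family $(\pi_t)_{t\in\RR}$ of representations of $G$ on $\HH\otimes\ell^2$ such that
\begin{itemize}
\item[(i)] $\pi_t(C^*(G))$ contains $A\otimes\K(\ell^2)$ as an ideal;
\item[(ii)] $\pi_t(G)''=A''\mathbin{\overline\otimes}\B(\ell^2)$;
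\item[(iii)] $\pi_t$ is not weakly contained in $\pi_{t'}$ for $t\neq t'$.
\end{itemize}
In particular, every factor of type $I_\infty$ or $II_\infty$ with separable predual is generated by a continuum of traceable representations of $G$, none of which weakly contains another.
\end{theorem}

\begin{corollary}\label{Cor-Main}
Let $n\geq2$.
\begin{itemize}
\item[(i)] Let $R$ be a countable integral domain whose field of fractions is not algebraic over a finite field. Then $\GL_n(R)$ and $\SL_n(R)$ have a continuum of characters of each of the types $I_\infty$ and $II_\infty$. So does every lattice in a non compact connected semisimple Lie group with finite center.
\item[(ii)] For a countable field $\KK$, the group $\GL_n(\KK)$ has an infinite character if and only if $\KK$ is not algebraic over a finite field.
\item[(iii)] A countable linear group is non amenable if and only if every $II_\infty$ factor with separable predual is generated by one of its traceable representations.
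\end{itemize}
\end{corollary}

For $\SL_n(\ZZ)$ with $n\geq4$, item (i) also improves on the countable family of type $I_\infty$ given in \cite{Bek}.

In view of Theorem~\ref{Theo-Main}, one would like to know whether every countable non amenable group has an infinite character. The answer is negative, even for groups with free subgroups.

\begin{theorem}\label{Theo-Example}
There exists a countable simple group $G$, containing a free group of rank two, whose only characters are the trivial character $1_G$ and the regular character $\delta_e$.
\end{theorem}

The two proofs rest on different ideas.
\begin{itemize}
\item As in \cite{Bek}, \cite{BeK} and \cite{Bou}, the representations in Theorem~\ref{Theo-Main} are induced from a subgroup. The main point is to find this subgroup in an arbitrary linear group. We use the ping-pong method of Tits \cite{Tit}, and choose the attracting points and hyperplanes so that their cross-ratios have no symmetry. This forces the spectral gap property (Proposition~\ref{Pro-Gap}).
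\item The group in Theorem~\ref{Theo-Example} has so many inner automorphisms that an infinite character would be compatible with conditional expectations onto many subgroups. We use these expectations to move an element of finite trace into smaller and smaller subgroups, and finally into the trivial one.
\end{itemize}

\begin{remark}
(i) Theorem 1 in \cite{Bek} concerns two classes of groups acting on trees. The non amenable groups acting with finite vertex stabilizers are acylindrically hyperbolic (\cite[Theorem 2.1]{MiO}), so Theorem~\ref{Theo-Main} applies to them. For the second class, which consists of groups acting on locally finite trees, we do not obtain characters of type $II_\infty$ in general. Proposition~\ref{Pro-Trees} shows that local finiteness is not needed for type $I_\infty$.

(ii) The group in Theorem~\ref{Theo-Example} is not finitely generated. We leave open whether every finitely generated non amenable group has an infinite character.
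\end{remark}

Section~\ref{S-Prel} collects the tools. Theorem~\ref{Theo-Main} and Corollary~\ref{Cor-Main} are proved in Section~\ref{S-Main}, and Theorem~\ref{Theo-Example} in Section~\ref{S-Example}.

\section{Some preliminary results}\label{S-Prel}

\subsection{$C^*$-algebras}\label{SS-Cstar}
For a subgroup $L$ of a group $H$, we view $C^*(L)$ as a subalgebra of $C^*(H)$. If $\psi$ is a positive definite function on $H$ with $\psi(e)=1$, pointwise multiplication by $\psi$ extends from $\CC[H]$ to a contraction $m_\psi$ of $C^*(H)$. If such functions $\psi_i$ converge pointwise to $\psi$, then $m_{\psi_i}(b)\to m_\psi(b)$ in norm for every $b\in C^*(H)$.

The indicator function of $L$ gives the conditional expectation $E_L:C^*(H)\to C^*(L)$. Multiplication by the indicator function of a coset $C=xL$ is the map $E_C:b\mapsto xE_L(x^{-1}b)$. We set $E_\emptyset=0$.

Part (i) of the next lemma is due to Olsen and Zame \cite{OlZ}.

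\begin{lemma}\label{Lem-Gen}
Let $A$ be a separable unital $C^*$-algebra, $B=A\otimes\K(\ell^2)$ and $B^+=B+\CC1$.
\begin{itemize}
\item[(i)] $B^+$ is generated by two unitaries from $1+B$.
\item[(ii)] Every proper closed ideal of $B^+$ is contained in $B$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $(a_k)_{k\geq1}$ be positive invertible contractions generating $A$, and let $e_{kl}$ be the matrix units. Set
$$x=\sum_k2^{-k}\,1\otimes e_{kk},\qquad y=\sum_k2^{-k}a_k\otimes(e_{k,k+1}+e_{k+1,k}).$$
The $C^*$-algebra generated by $x$ and $y$ contains $1\otimes e_{kk}$, hence $a_k\otimes e_{k,k+1}$, hence $a_k\otimes e_{kk}$ and $1\otimes e_{k,k+1}$. So it is $B$. Since $\|x\|,\|y\|\leq1$, the unitaries $e^{ix}$ and $e^{iy}$ generate $B^+$.

(ii) A closed ideal not contained in $B$ contains some $1-b$ with $b\in B$. For large $k$, the compression of $1-b$ by $1\otimes e_{kk}$ is invertible in $A\otimes e_{kk}$. So the ideal contains $1\otimes e_{kk}$, hence $B$, hence $1$.
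\end{proof}

Let $\pi$ be a traceable representation of $G$, with factor $\M$ and trace $\tau$. Write $\|x\|_2=\tau(x^*x)^{1/2}$ for $x\in\M$. On bounded sets, this function is lower semi-continuous for the weak operator topology. For a subgroup $H$ of $G$, the set
$$\nn_H=\{b\in C^*(H)\mid\|\pi(b)\|_2<\infty\}$$
is a self-adjoint two-sided ideal of $C^*(H)$. We call $H$ \textbf{active} (for $\pi$) if $\pi(\nn_H)\neq0$. The group $G$ is active, and so is every subgroup containing an active one. The trace $\tau$ is finite if and only if $\{e\}$ is active.

\begin{lemma}\label{Lem-Active}
Every active subgroup $H$ contains a finitely generated active subgroup.
\end{lemma}

\begin{proof}
Choose a positive $a\in\nn_H$ with $\|\pi(a)\|=1$ and a self-adjoint $b\in\CC[H]$ with $\|a-b\|<1/4$. Let $p$ be the spectral projection of $\pi(b)$ for $(1/2,\infty)$. Then $p\neq0$ and $p\pi(a)p\geq p/4$, so $\tau(p)<\infty$. If $L$ is the subgroup generated by the support of $b$, it follows that $(b-1/2)_+$ lies in $\nn_L$ and has a non-zero image under $\pi$.
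\end{proof}

\subsection{Induced representations}
The following criterion refines the arguments used in \cite{Bek} and in \cite[Proposition 1.1]{Bou}. We write $F^{\rm ab}=F/[F,F]$.

\begin{proposition}\label{Pro-Ind}
Let $H\subset N$ be subgroups of a countable group $G$, with $H$ of infinite index in $G$ and normal of finite index in $N$. Let $q:H\to F$ be a homomorphism onto a non abelian free group of finite rank. Assume that
\begin{itemize}
\item[(1)] there is no $H$-invariant mean on $(G\setminus N)/H$;
\item[(2)] $N$ normalizes $\ker q$, and the resulting action of $N/H$ on $F^{\rm ab}$ is faithful.
\end{itemize}
Then, for every $A$ as in Theorem~\ref{Theo-Main}, there is a family of representations of $G$ with the properties (i), (ii) and (iii) stated there.
\end{proposition}

\begin{proof}
Let $B=A\otimes\K(\ell^2)$. By Lemma~\ref{Lem-Gen}, there is a representation $\sigma:F\to1+B$ whose image generates $B^+$. For an injective homomorphism $\chi$ from $F^{\rm ab}$ to the unit circle, set
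$$\sigma_\chi=(\chi\sigma)\circ q,\qquad\pi_\chi=\Ind_H^G\sigma_\chi.$$
Then $\sigma_\chi(C^*(H))=B^+$, and the composition of $\sigma_\chi$ with $B^+\to B^+/B=\CC$ is $\chi\circ q$. By Lemma~\ref{Lem-Gen}(ii), this is the only one dimensional representation weakly contained in $\sigma_\chi$.

The space of $\pi_\chi$ is a direct sum of copies of $\HH\otimes\ell^2$ indexed by $G/H$. Accordingly,
$$\pi_\chi|_H=\sigma_\chi\oplus\pi'\oplus\pi'',$$
where $\pi'$ is the sum of the conjugates of $\sigma_\chi$ by the non trivial elements of $N/H$, and $\pi''$ acts on the summands indexed by $(G\setminus N)/H$.

No one dimensional representation $\psi$ of $H$ is weakly contained in $\pi''$. Otherwise, there would be unit vectors $\xi_i$ with $\|\pi''(h)\xi_i-\psi(h)\xi_i\|\to0$ for all $h\in H$. A weak-$*$ limit point of the probability measures $x\mapsto\|\xi_i(x)\|^2$ would then contradict (1).

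A one dimensional representation weakly contained in a finite direct sum is weakly contained in a summand. So, those weakly contained in $\pi_\chi|_H$ are exactly the $N$-conjugates of $\chi\circ q$. There is a continuum of injective $\chi$, and their $N$-orbits are finite. Taking one $\chi$ from each orbit gives (iii).

By (2) and the injectivity of $\chi$, the stabilizer of $\chi$ in $N/H$ is trivial. Hence $\chi\circ q$ is not weakly contained in $\pi'\oplus\pi''$. This means that the ideal $\sigma_\chi(\ker(\pi'\oplus\pi''))$ of $B^+$ is not contained in $B$. It is therefore equal to $B^+$.

Use coset representatives to identify the space of $\pi_\chi$ with $\HH\otimes\ell^2\otimes\ell^2(G/H)$. We have just shown that $\pi_\chi(C^*(H))$ contains $B^+\otimes e_{H,H}$. For $g\in G$ and $x,y\in G/H$, there is $h\in H$ such that
$$\pi_\chi(g)(b\otimes e_{x,y})=\sigma_\chi(h)b\otimes e_{gx,y}\qquad\text{for all }b\in B^+.$$
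It follows that $\pi_\chi(C^*(G))$ contains $B\otimes\K(\ell^2(G/H))$ as an ideal. This ideal acts non degenerately, so its bicommutant is $\pi_\chi(G)''$. Identifying $\ell^2\otimes\ell^2(G/H)$ with $\ell^2$, we obtain (i) and (ii).
\end{proof}

\subsection{Invariant means and free groups}
The next lemma will let us pass from a subgroup of finite index to the whole group.

\begin{lemma}\label{Lem-FiniteIndex}
Let $G_0$ be a normal subgroup of finite index in $G$. Let $H_0\subset G_0$ have the spectral gap property in $G_0$, and let $N$ be the normalizer of $H_0$ in $G$. Then $N\cap G_0=H_0$, and there is no $H_0$-invariant mean on $(G\setminus N)/H_0$.
\end{lemma}

\begin{proof}
The only $H_0$-invariant mean on $G_0/H_0$ is the Dirac mass at $H_0$. In particular, $H_0$ has no other fixed point there, and so $N\cap G_0=H_0$.

For $H_0$-invariant means $m,m'$ on $G/H_0$, the formula
$$(m'*m)(Y)=\int m(g^{-1}Y)\,dm'(gH_0),\qquad Y\subset G/H_0,$$
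defines an $H_0$-invariant mean. If $m$ and $m'$ are carried by $cG_0/H_0$ and $c'G_0/H_0$, then $m'*m$ is carried by $c'cG_0/H_0$.

Suppose that $m$ is an invariant mean on $(G\setminus N)/H_0$. Restricting and normalizing it, we may assume that it is carried by one set $cG_0/H_0$. Choose $k\geq2$ with $c^k\in G_0$, and let $m'$ be a product of $k-1$ copies of $m$. Then $m'*m$ is the Dirac mass at $H_0$, that is,
$$\int m(\{g^{-1}H_0\})\,dm'(gH_0)=1.$$
So $m$ has atoms of mass arbitrarily close to $1$, and is therefore the Dirac mass at a fixed point $yH_0$. Thus $y^{-1}H_0y\subset H_0$. The point $y^kH_0\in G_0/H_0$ is fixed as well, so $y^k\in H_0$. Hence $H_0=y^{-k}H_0y^k\subset y^{-1}H_0y$ and $y\in N$, a contradiction.
\end{proof}

Let $F$ be a free group of finite rank, and let $S$ consist of a basis and its inverses. We call a subgroup of $F$ \textbf{full} if, for every $s\in S$, it contains a reduced word beginning with $s$. A point of an $F$-set is full if its stabilizer is full.

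\begin{lemma}\label{Lem-Full}
If $F$ is non abelian, every invariant mean $m$ on an $F$-set $X$ gives mass $1$ to the set of full points.
\end{lemma}

\begin{proof}
Let $X_s$ be the set of points fixed by no word beginning with $s$, and let $Y_t=\bigcap_{s\neq t}X_s$. For $t\neq t'$, the set $Y_t\cap Y_{t'}$ consists of the points with trivial stabilizer. It has mass $0$, as $F$ is not amenable.

If $l$ begins with a letter other than $s^{-1}$, then $sls^{-1}$ begins with $s$. Hence $s^{-1}X_s\subset Y_{s^{-1}}$, and so
$$\sum_{t\neq s}m(Y_t)\leq m(X_s)\leq m(Y_{s^{-1}}).$$
Summing over $s$ and using $|S|\geq4$, we see that all these masses vanish.
\end{proof}

The following lemma is needed for Theorem~\ref{Theo-Example}.

\begin{lemma}\label{Lem-Folner}
Let $\Sigma\subset F$ be finite and $\varepsilon>0$. There are $F$-sets $X_1,\dots,X_k$ with finitely generated stabilizers, and finitely supported unit vectors $\xi_i\in\ell^2(X_i)$, such that $F$ acts freely on $X_1\times\dots\times X_k$ and
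$$|\langle g\xi_i\mid\xi_i\rangle-1|<\varepsilon\qquad\text{for all }g\in\Sigma,\ 1\leq i\leq k.$$
\end{lemma}

\begin{proof}
Let $r$ be a large integer and $Q$ a finite quotient of $F$ into which the ball of radius $r$ injects. We construct one $F$-set $X_w$ for every reduced word $w$ of length $r$. Let $w_1,\dots,w_r$ be the non trivial suffixes of $w$.

There is a set $D\subset Q$ which meets $\{w_1x,\dots,w_rx\}$ for every $x\in Q$ and satisfies $|D|\leq|Q|(1+\log r)/r$. To see this, select each point of $Q$ independently with probability $p=(\log r)/r$, and add one point for each set which is missed. The expected number of points is at most $(p+(1-p)^r)|Q|$.

Let $Y=Q\setminus D$, and consider the labelled subgraph of the Cayley graph of $Q$ spanned by $Y$. Attach a tree at each missing edge, so as to get the Schreier graph of an $F$-set $X_w\supset Y$. Its stabilizers are finitely generated, since $Y$ is finite. For $s\in S$, at most $|D|$ points of $Y$ are moved out of $Y$ by $s$. So, for large $r$, the normalized indicator function of $Y$ satisfies the required inequality.

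Let $u\neq e$ be cyclically reduced, and let $w$ be the suffix of length $r$ of $u^r$. Suppose that $u$ fixes a point $x\in X_w$. Then $u^r$ traces a cyclically reduced closed path, which cannot enter the attached trees. So $x,w_1x,\dots,w_rx$ all lie in $Y$, contrary to the choice of $D$. Hence neither $u$ nor any of its conjugates has a fixed point in $X_w$.
\end{proof}

\subsection{Linear groups over a valued field}
A linear map over an algebraically closed valued field is \emph{proximal} if exactly one of its eigenvalues, counted with multiplicity, has maximal absolute value. The corresponding eigenline is its \emph{attracting line}. The next lemma follows \cite{Tit}; the products used at the end of its proof appear in \cite{BrG}.

\begin{lemma}\label{Lem-Linear}
Let $G$ be a countable non amenable linear group. There exist a normal subgroup $G_0$ of finite index, an algebraically closed field $\Omega$ which is complete for a non trivial absolute value, an $\Omega$-vector space $V$ with $2\leq\dim V<\infty$, and a homomorphism $G_0\to\GL(V)$ whose image $\Gamma$ has the following properties:
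\begin{itemize}
\item[(i)] $\Gamma$ acts irreducibly on $V$ and has a connected Zariski closure;
\item[(ii)] there are $a_n\in\Gamma$ and $\alpha_n,\beta_n\in\Omega^*$ such that $\alpha_na_n$ and $\beta_na_n^{-1}$ converge to maps of rank one.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $G\subset\GL_d(\KK)$, with $\KK$ countable and algebraically closed. Let $G_0$ be the intersection of $G$ with the identity component of its Zariski closure. Choose a finitely generated non amenable subgroup $\Lambda$ of $[G_0,G_0]$.

Suppose that all eigenvalues of elements of $\Lambda$ are roots of unity. They have degree at most $d$ over a finitely generated field, so there are finitely many of them. By Burnside's theorem, an irreducible group with finitely many traces is finite. So $\Lambda$ acts through a finite group on each composition factor of $\KK^d$. It is then virtually nilpotent, which is absurd. Hence some $a\in\Lambda$ has an eigenvalue $z$ of infinite order.

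By \cite[Lemma 4.1]{Tit}, the field generated by the eigenvalues of $a$ embeds in a local field $\kk$ in which $|z|\neq1$. Let $\Omega$ be the completion of an algebraic closure of $\kk$. It is algebraically closed and uncountable, so the embedding extends to an embedding of $\KK$ in $\Omega$.

Since $a\in[G_0,G_0]$, it has determinant $1$ in every finite dimensional representation of $G_0$. In particular, its spectral radius on $\Omega^d$ is larger than $1$. So $a$ is proximal on some exterior power of $\Omega^d$, with dominant eigenvalue $\lambda$ satisfying $|\lambda|>1$. Let $V$ be the composition factor for $G_0$ in which $\lambda$ occurs. Then $\dim V\geq2$ and (i) holds.

On $V$, the maps $\lambda^{-n}a^n$ converge to a map $p$ of rank one. The Jordan form of $a$ has entries in $\kk$. So, along a subsequence, suitable multiples of $a^{-n}$ converge to a map $c\neq0$. By irreducibility, each of the conditions $phc\neq0$ and $ph^{-1}c\neq0$ defines a non empty Zariski open set of elements $h\in\Gamma$. By connectedness, some $h$ satisfies both. Then $a_n=a^nha^{-n}$ satisfies (ii) along the subsequence.
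\end{proof}

\section{Proofs of Theorem~\ref{Theo-Main} and Corollary~\ref{Cor-Main}}\label{S-Main}

\subsection{A free subgroup with the spectral gap property}

\begin{proposition}\label{Pro-Gap}
Let $\Gamma\subset\GL(V)$ be as in Lemma~\ref{Lem-Linear}, and let $P\Gamma$ be its image in $\PGL(V)$. Then $P\Gamma$ has a non abelian free subgroup $F$ of finite rank and infinite index which has the spectral gap property and contains no non trivial normal subgroup of $P\Gamma$.
\end{proposition}

\begin{proof}
Fix a norm on $V$. For $v\in V$ and $f\in V^*$, let $v\otimes f$ be the map $x\mapsto f(x)v$. Write
$$\lim_n\alpha_na_n=v^+\otimes f^-,\qquad\lim_n\beta_na_n^{-1}=v^-\otimes f^+,$$
and set $\delta_n=\alpha_n\beta_n$. The scalar maps $\delta_nI$ converge to the product of these two limits, taken in either order. As $\dim V\geq2$, it follows that $\delta_n\to0$ and $f^+(v^+)=f^-(v^-)=0$.

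Let $F$ be a free group with a finite basis $S^+$, where $|S^+|\geq\max(3,\dim V)$. Let $S^-$ be the set of inverses and $S=S^+\cup S^-$. Given $(h_s)\in\Gamma^S$, put
$$v_s=h_sv^\pm,\qquad f_s=f^\pm\circ h_s^{-1}\qquad\text{for }s\in S^\pm.$$
Note that $f_s(v_s)=0$. For four distinct letters, consider the cross-ratio
$$[s,t,s',t']=\frac{f_s(v_t)\,f_{s'}(v_{t'})}{f_s(v_{t'})\,f_{s'}(v_t)}.$$

\step{First} We can choose $(h_s)$ so that
\begin{itemize}
\item[(G1)] $f_s(v_t)\neq0$ for $s\neq t$;
\item[(G2)] the vectors $v_s$ span $V$;
\item[(G3)] no non trivial permutation of $S$ preserves all the cross-ratios.
\end{itemize}

Indeed, $\Gamma^S$ is irreducible for the Zariski topology, and we are imposing finitely many open conditions. So it suffices to satisfy them one at a time. For (G1) and (G2), this is possible because $\Gamma$ acts irreducibly. Observe that, under (G1), no two of the $v_s$ are proportional, nor are two of the $f_s$.

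Let $\sigma$ be a permutation of $S$ which moves a letter $t$. Choose distinct $s,s',t'$ outside $\{t,\sigma^{-1}t\}$. Start from a tuple satisfying (G1) and vary $h_t$ alone. Then $[\sigma s,\sigma t,\sigma s',\sigma t']$ is constant. If $[s,t,s',t']$ were constant too, some form $f_s-cf_{s'}$ would vanish on $\Gamma v_t$, and $f_s$ would be proportional to $f_{s'}$. So the two cross-ratios differ for some $h_t$.

\medskip
We fix such a tuple. For $s\in S^+$, set
$$M_s=\alpha_nh_sa_nh_{s^{-1}}^{-1},\qquad M_{s^{-1}}=\beta_nh_{s^{-1}}a_n^{-1}h_s^{-1}.$$
These maps depend on $n$. For every $s\in S$, we have
$$M_sM_{s^{-1}}=\delta_nI,\qquad\lim_nM_s=v_s\otimes f_{s^{-1}}.$$
For a reduced word $w=s_1\cdots s_m$, let $M_w=M_{s_1}\cdots M_{s_m}$ and $|w|=m$. The classes of the $M_w$ define a homomorphism $F\to P\Gamma$.

\step{Second} There is $c>0$ such that the following holds for all large $n$ and all $w\neq e$. We have $\|M_w\|\geq c^{|w|}$, and both $M_w$ and its contragredient are proximal. If $w$ begins with $s$, their attracting lines are spanned by vectors $v(w)\in V$ and $f(w)\in V^*$ which tend to $v_s$ and $f_s$ as $n\to\infty$, uniformly in $w$.

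Indeed, choose $e_s\in V^*$ with $e_s(v_s)=1$. For a small $\eta>0$, let
$$U_s=\{x\in V\mid e_s(x)=1,\ \|x-v_s\|\leq\eta\}.$$
Let $t\neq s^{-1}$. By (G1), $|f_{s^{-1}}|$ is bounded away from $0$ on $U_t$. So the maps $x\mapsto M_sx/e_s(M_sx)$ converge uniformly on $U_t$ to the constant $v_s$, and their Lipschitz constants tend to $0$. For large $n$, they send $U_t$ into $U_s$ and are $1/2$-Lipschitz. Moreover, $\|M_sx\|\geq c\|x\|$ on $U_t$, with $c>0$ independent of $n$. This gives the bound on $\|M_w\|$.

If $w$ is cyclically reduced and begins with $s$, then $M_w$ induces a $1/2$-Lipschitz map from $U_s$ to itself. Its fixed point $x$ is an eigenvector, with eigenvalue $\lambda$, say. The differential at $x$ is the map induced by $\lambda^{-1}M_w$ on $V/\Omega x$. Hence the other eigenvalues have absolute value at most $|\lambda|/2$.

An arbitrary $w$ is a reduced product $uw'u^{-1}$ with $w'$ cyclically reduced. So $M_w$ is proximal, and its attracting line is the image under $M_u$ of that of $M_{w'}$. This line meets $U_s$, where $s$ is the first letter of $w$. As $\eta$ is arbitrary, the assertion about $v(w)$ follows. The same argument applies on $V^*$ to the maps $f\mapsto f\circ M_{s^{-1}}$, which converge to $f\mapsto f(v_{s^{-1}})f_s$.

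\medskip
In particular, $F\to P\Gamma$ is injective for large $n$, and we identify $F$ with its image.

\step{Third} Let $\U$ be a neighbourhood of the identity in $\PGL(V)$. For all large $n$ and all $g\in\PGL(V)$, the following hold:
\begin{itemize}
\item[(A)] if $F\cap gFg^{-1}$ is full, then $gF$ meets $\U$;
\item[(B)] if $g$ centralizes a full subgroup of $F$, then $g=e$.
\end{itemize}

To prove (A), choose for every $s\in S$ a word $l_s\in F\cap gFg^{-1}$ beginning with $s$, and put $l_s'=g^{-1}l_sg\in F$. The positive powers of $l_s$ begin with $s$. So no two of the $l_s$ have a common positive power, and the same is true of the $l'_s$. Hence the ends $\lim_k(l'_s)^k$ of the Cayley tree of $F$ are pairwise distinct. Replacing $g$ by $gu$, with $u\in F$, translates these ends by $u^{-1}$. Taking for $u$ the median of three of them, we may assume that the map
$$\sigma:S\to S,\qquad s\mapsto\text{the first letter of }l'_s,$$
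takes at least three values.

Lift $g$ to $\GL(V)$. There are non-zero scalars $\lambda_s,\mu_s$ with
$$gv(l_s')=\lambda_sv(l_s),\qquad f(l_s)\circ g=\mu_sf(l_s').$$
Therefore
\begin{equation}\label{Eq-Scalars}
\lambda_t\,f(l_s)(v(l_t))=\mu_s\,f(l'_s)(v(l'_t))\qquad\text{for all }s,t\in S.
\end{equation}
So the families $(v(l_s),f(l_s))_s$ and $(v(l'_s),f(l'_s))_s$ have the same cross-ratios. By the second step, those of the first family are close to the non-zero numbers $[s,t,s',t']$. Here and below, the errors tend to $0$ as $n\to\infty$, uniformly in $g$ and in the words $l_s$.

Suppose that $\sigma s=\sigma t$ for some $s\neq t$. Choose $s',t'$ such that $\sigma s,\sigma s',\sigma t'$ are distinct. Since $f_{\sigma s}(v_{\sigma t})=0$, the cross-ratio of the second family at $(s,t,s',t')$ is close to $0$. This is impossible for large $n$. So $\sigma$ is a permutation, and (G3) shows that it is the identity for large $n$.

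Now (G1) and \eqref{Eq-Scalars} show that $\lambda_t/\mu_s$ is close to $1$ whenever $s\neq t$. After rescaling $g$, all the $\lambda_t$ are therefore close to $1$. Both $v(l_t)$ and $v(l_t')$ are close to $v_t$. By (G2), $g$ is close to $I$, and (A) follows.

In the situation of (B), we can take $l'_s=l_s$. Then \eqref{Eq-Scalars} gives $\lambda_t=\mu_s$ for $s\neq t$, so all the $\lambda_t$ are equal. The vectors $v(l_t)$ span $V$ for large $n$, and so $g$ is a scalar.

\step{Fourth} There is a neighbourhood $\U$ of the identity with the following property for all large $n$: if $sg=g'u$, with $g,g'\in\U$, $s\in S$ and $u\in F$, then $u=s$.

Indeed, the function $\kappa(g)=\|g\|\,\|g^{-1}\|$ is well defined and submultiplicative on $\PGL(V)$. Since $M_wM_{w^{-1}}=\delta_n^{|w|}I$, there is a constant $C$ such that
\begin{equation}\label{Eq-Kappa}
\kappa(w)\geq(c^2/|\delta_n|)^{|w|}\quad(w\in F),\qquad\kappa(s)\leq C/|\delta_n|\quad(s\in S).
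\end{equation}
Let $\U$ be the image of $\{g\mid\|g-I\|\leq\eta\}$, where $\eta\leq1/2$. Then $\kappa\leq3$ on $\U$. So $sg=g'u$ implies $\kappa(s)/9\leq\kappa(u)\leq9\kappa(s)$. For large $n$, this forces $u\in S$.

The maps $M_sg$ and $g'M_u$ are then proportional. If $\eta$ is small and $n$ is large, they are close to $v_s\otimes f_{s^{-1}}$ and $v_u\otimes f_{u^{-1}}$. These two maps are proportional only if $u=s$.

\step{Fifth} For large $n$, the subgroup $F$ has the required properties.

Take $\U$ from the fourth step, and then $n$ large. By \eqref{Eq-Kappa}, a given non trivial element of $P\Gamma$ is not in $F$ for large $n$. So we may assume that $X=(P\Gamma/F)\setminus\{F\}$ is not empty.

The stabilizer in $F$ of a coset $gF$ is $F\cap gFg^{-1}$. Choose a representative $g_x\neq e$ of each coset $x\in X$. By (A), we can take $g_x\in\U$ whenever $x$ is full. If $s\in S$ and both $x$ and $sx$ are full, the fourth step gives
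\begin{equation}\label{Eq-Equiv}
g_{sx}=sg_xs^{-1}.
\end{equation}

Suppose that $X$ has an $F$-invariant mean. By Lemma~\ref{Lem-Full} and \eqref{Eq-Equiv}, its image under $x\mapsto g_x$ is a mean on $P\Gamma\setminus\{e\}$ which is invariant under conjugation by $F$. By Lemma~\ref{Lem-Full} again, some non trivial element centralizes a full subgroup. This contradicts (B). So $F$ has the spectral gap property, and in particular $X$ is infinite.

Finally, suppose that $F$ contains a non trivial normal subgroup $L$ of $P\Gamma$. A non trivial element of $F$ has conjugates beginning with any given letter, so $L$ is full. As $L$ acts trivially on $X$, all points of $X$ are full. By \eqref{Eq-Equiv}, every $g_x$ then centralizes $L$, which again contradicts (B).
\end{proof}

\subsection{Proof of Theorem~\ref{Theo-Main}}
We check the hypotheses of Proposition~\ref{Pro-Ind}.

\medskip\noindent
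(a) Let $p:G_0\to P\Gamma$ be the surjection given by Lemma~\ref{Lem-Linear}, and let $F$ be as in Proposition~\ref{Pro-Gap}. Then $H_0=p^{-1}(F)$ has infinite index and the spectral gap property in $G_0$. Let $N$ be its normalizer in $G$. By Lemma~\ref{Lem-FiniteIndex}, $N/H_0$ is finite.

The kernel of $p$ is the largest normal subgroup of $G_0$ contained in $H_0$. So $N$ normalizes it, and acts on $F=H_0/\ker p$. Let $H\supset H_0$ be the normal subgroup of $N$ consisting of the elements which act by inner automorphisms. As $F$ has trivial center, we obtain an $N$-equivariant surjection $q:H\to F$.

The finite group $N/H$ embeds in $\Out(F)$. By a theorem of Baumslag and Taylor \cite{BaT}, the kernel of $\Out(F)\to\operatorname{Aut}(F^{\rm ab})$ is torsion free. This gives (2). An $H$-invariant mean on $(G\setminus N)/H$ would lift, by averaging over the finite fibres, to an $H_0$-invariant mean on $(G\setminus N)/H_0$. So (1) follows from Lemma~\ref{Lem-FiniteIndex}.

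\medskip\noindent
(b) By \cite[Theorem 1.2]{Osi} and \cite[Theorem 2.24 and Proposition 4.33]{DGO}, $G$ has a subgroup $H\cong F_2\times Z$, with $Z$ finite, such that $H\cap gHg^{-1}$ is finite for all $g\notin H$. If $H=G$, we are in case (a). Otherwise, the non amenable group $H$ acts with finite stabilizers on the non empty set $(G\setminus H)/H$. This set is therefore infinite and has no invariant mean. We take $N=H$, and for $q$ the projection onto $F_2$.

\medskip
It remains to deduce the last assertion. A factor of type $I_\infty$ or $II_\infty$ with separable predual is of the form $\M_0\mathbin{\overline\otimes}\B(\ell^2)$, where $\M_0$ is a finite factor on a separable Hilbert space. Let $A$ be a weakly dense separable unital $C^*$-subalgebra of $\M_0$. Then $\pi_t(C^*(G))$ contains the finite projection $1\otimes e_{11}$, and so $\pi_t$ is traceable. \qed

\subsection{Proof of Corollary~\ref{Cor-Main}}
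(i) The groups $\GL_n(R)$ and $\SL_n(R)$ contain $\SL_2(\ZZ)$ or $\SL_2(\mathbf F_p[T])$, so they are not amenable. For a lattice, apply Theorem~\ref{Theo-Main} to its image under the adjoint representation, which is a non amenable linear quotient.

(ii) One implication follows from (i). The other is Rosenberg's theorem \cite{Ros}.

(iii) Representations of amenable groups generate injective von Neumann algebras, and the $II_\infty$ factor $L(F_2)\mathbin{\overline\otimes}\B(\ell^2)$ is not injective. The converse is part of Theorem~\ref{Theo-Main}. \qed

\subsection{Groups acting on trees}
Both hypotheses of \cite[Theorem 1]{Bek} imply the hypothesis below. The proof is Bekka's, with a free subgroup in place of the locally compact closure.

\begin{proposition}\label{Pro-Trees}
Let $G$ be a countable group acting on a tree $X$, and containing two hyperbolic elements without a common fixed end. Then $G$ has a continuum of infinite dimensional irreducible traceable representations, no two of which are weakly equivalent.
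\end{proposition}

\begin{proof}
Julg and Valette \cite{JuV} constructed representations $(\pi_t)_{t\in[0,1]}$ on $\ell^2(X^0)$, where $X^0$ is the vertex set, with the following properties (see \cite[\S3.1]{Bek}). The representation $\pi_0$ is the natural one, and $\pi_1$ contains $1_G$. For $a\in C^*(G)$, the operator $\pi_t(a)-\pi_0(a)$ is compact and its norm is continuous in $t$. For $0<t<1$, there is a total family $(\xi_x)_{x\in X^0}$ with $\langle\pi_t(g)\xi_x\mid\xi_y\rangle=t^{d(gx,y)}$.

High powers of the two hyperbolic elements generate a free group $F$ of rank two which acts freely on $X$, with proper orbit maps. So $\pi_0|_F$ is a multiple of the regular representation, and there is $a\in C^*(F)$ with $\pi_0(a)=0$ and $1_G(a)=1$.

For $0<r<1$, choose $t\in(0,1)$ with $\|\pi_t(a)\|=r$. Under $\pi_t$, the closed ideal generated by $a$ acts by compact operators. So its essential subspace is a direct sum of irreducible representations of $G$. One of them, say $\sigma_r$, satisfies $\|\sigma_r(a)\|=r$. It is traceable, and its weak equivalence class determines $r$. It is infinite dimensional, because its matrix coefficients vanish at infinity on $F$.
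\end{proof}

\section{Proof of Theorem~\ref{Theo-Example}}\label{S-Example}

Unless stated otherwise, groups in this section carry their profinite topology. We will use M.~Hall's theorem \cite{Hal} that finitely generated subgroups of a free group are closed. It implies the same statement for virtually free groups.

\subsection{Two ways of enlarging a group}
Let $K$ be a finitely generated residually finite group. The first construction is a version of the mitosis of Baumslag, Dyer and Heller \cite{BDH}. Write $K\wr\ZZ/2=(K\times K)\rtimes\langle s\rangle$, and form the HNN extension
$$K^\sharp=\langle K\wr\ZZ/2,\ d\mid d(k,e)d^{-1}=(k,k)\text{ for all }k\in K\rangle.$$
We identify $K$ with $K\times\{e\}$. The construction is functorial, and $Q^\sharp$ is virtually free when $Q$ is finite. Let $T_K$ be the Bass--Serre tree of $K^\sharp$.

\begin{lemma}\label{Lem-Sharp}
\begin{itemize}
\item[(i)] $K^\sharp$ is finitely generated and residually finite.
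\item[(ii)] For every normal subgroup $N$ of finite index in $K$, some normal subgroup of finite index in $K^\sharp$ meets $K\times K$ exactly in $N\times N$.
\item[(iii)] A finitely generated subgroup $\Lambda$ of $K^\sharp$ which acts freely on $T_K$ injects into $Q^\sharp$ for some finite quotient $Q$ of $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider an element of $K\wr\ZZ/2$ lying outside one of the subgroups $\{e\}$, $K\times\{e\}$, or the diagonal. Its image in $Q\wr\ZZ/2$ lies outside the corresponding subgroup, for all sufficiently large finite quotients $Q$. By Britton's lemma, every non trivial element of $K^\sharp$ therefore survives in some $Q^\sharp$. This proves (i). For (ii), pull back a free normal subgroup of finite index in $(K/N)^\sharp$.

The same observation shows that two distinct edges of $T_K$ with a common vertex have distinct images in $T_Q$, for large $Q$. The group $\Lambda$ preserves a subtree $T$ with finitely many orbits of edges. As the action is free, $T$ is locally finite, and there are finitely many orbits of pairs of adjacent edges. So, for large $Q$, the equivariant map $T\to T_Q$ is locally injective, and hence injective. This proves (iii).
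\end{proof}

The second construction is the Krasner--Kaloujnine embedding. Let $K_0$ be a normal subgroup of finite index in $K$. Let $W(K,K_0)$ be the group of permutations of $K$ which commute with the right translations by $K_0$. It is isomorphic to $K_0\wr\Sym(K/K_0)$, so it is finitely generated and residually finite. It contains $K$, acting by left translations.

\begin{lemma}\label{Lem-W}
\begin{itemize}
\item[(i)] The inclusion $K\to W(K,K_0)$ is a topological embedding.
\item[(ii)] Let $H\times Q$ be a subgroup of $K$ and $\varphi:H\to Q$ a homomorphism with $(H\times Q)\cap K_0\subset\ker\varphi$. There is $w\in W(K,K_0)$ such that $whw^{-1}=h\varphi(h)$ for all $h\in H$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The permutations which preserve every coset of $K_0$ form a subgroup of finite index. It meets $K$ in $K_0$, and $w\mapsto w(e)$ is a homomorphic retraction of it onto $K_0$.

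(ii) Let $x$ run through representatives of $(H\times Q)\backslash K/K_0$, and set
$$w(hqxk)=h\varphi(h)qxk\qquad(h\in H,\ q\in Q,\ k\in K_0).$$
If $hqxk=h'q'xk'$, then $(h'q')^{-1}hq\in K_0$, and so $\varphi(h)=\varphi(h')$. Hence $w$ is well defined. Its inverse is given by the same formula with $\varphi(h)^{-1}$ in place of $\varphi(h)$. The formula shows that $w\in W(K,K_0)$, and that $w(hy)=h\varphi(h)w(y)$ for $h\in H$ and $y\in K$.
\end{proof}

\subsection{Construction of the group}
Let $G_1$ be the free group of rank two. Suppose that we have constructed finitely generated residually finite groups $G_1\subset\dots\subset G_n$, the inclusions being topological embeddings. Choose a normal subgroup $N_n$ of finite index in $G_n$ such that, for every $m\leq n$, the group $N_n\cap G_m$ lies in all subgroups of $G_m$ of index at most $n$. By Lemma~\ref{Lem-Sharp}, there is a normal subgroup $K_n$ of finite index in $G_n^\sharp$ which meets $G_n\times G_n$ in $N_n\times N_n$. Set
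$$G_{n+1}=W(G_n^\sharp,K_n).$$
By Lemmas~\ref{Lem-Sharp} and~\ref{Lem-W}, $G_n\to G_{n+1}$ is a topological embedding. We define
$$G=\bigcup_nG_n.$$
From now on, \emph{a subgroup $H$ of some $G_m$ carries the topology induced from $G_m$}. This topology does not depend on $m$.

The indices of the $K_n$ tend to infinity, so $G$ contains a copy of every finite group. Let $s_n,d_n\in G$ be the elements $s,d$ of $G_n^\sharp$, and put $\iota_n(g)=s_ngs_n$ for $g\in G_n$. Then $\iota_n(G_n)$ commutes with $G_n$, and
\begin{equation}\label{Eq-Mitosis}
d_ngd_n^{-1}=g\,\iota_n(g)\qquad\text{for all }g\in G_n.
\end{equation}

\begin{lemma}\label{Lem-Twist}
Let $H$ be a subgroup of some $G_m$, let $Q$ be a finite subgroup of $G$, and let $\varphi:H\to Q$ be a continuous homomorphism. For all large $n$, there is $w_n\in G$ such that
$$w_nhw_n^{-1}=h\,\iota_n(\varphi(h))\qquad\text{for all }h\in H.$$
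\end{lemma}

\begin{proof}
For large $n$, the group $G_n$ contains $H$ and $Q$, and we have $H\cap N_n\subset\ker\varphi$ and $Q\cap N_n=\{e\}$. Apply Lemma~\ref{Lem-W}(ii) to the subgroup $H\times\iota_n(Q)$ of $G_n^\sharp$.
\end{proof}

\begin{lemma}\label{Lem-Simple}
The group $G$ is simple.
\end{lemma}

\begin{proof}
Let $L\neq\{e\}$ be a normal subgroup. For $\varphi$ as in Lemma~\ref{Lem-Twist}, we have $\varphi(H\cap L)\subset L$, since $\iota_n$ is a conjugation. A non trivial element of $L\cap G_m$ survives in a finite quotient of $G_m$, and this quotient embeds in a finite simple alternating subgroup of $G$. So $L$ contains that subgroup, and hence an involution $u$. Using $\varphi:\langle u\rangle\to\langle s_n\rangle$, we see that $s_n\in L$ for all $n$.

Thus $g\equiv\iota_n(g)$ modulo $L$ for $g\in G_n$, and so $G/L$ is abelian. Now \eqref{Eq-Mitosis} gives $g\equiv g^2$, whence $L=G$.
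\end{proof}

\subsection{The characters of $G$}
Let $\pi$ be a traceable representation of $G$, with factor $\M$ and trace $\tau$. We use the notation of Subsection~\ref{SS-Cstar}. By Lemma~\ref{Lem-Active}, there are $m_0$ and $b_0\in\nn_{G_{m_0}}$ with $\pi(b_0)\neq0$.

Fix a free ultrafilter $\omega$ on the positive integers. For $g\in G$, the weak limit of $\pi(\iota_n(g))$ along $\omega$ is central in $\M$, so it is a scalar $\theta(g)$. The function $\theta$ is positive definite and $\theta(e)=1$. For $x=\pi(b_0^*b_0)$, we have
$$\theta(g)\tau(x)=\lim_\omega\tau\big(x\pi(\iota_n(g))\big).$$
Since $x$ commutes with $\pi(\iota_n(G_n))$ for $n\geq m_0$, it follows that $\theta$ is invariant under conjugation. So $\{g\mid\theta(g)=1\}$ is a normal subgroup of $G$.

Assume, by contradiction, that $\tau(1)=\infty$.

\step{First} We have $\theta(g)\neq1$ for all $g\neq e$.

Indeed, otherwise $\theta=1$, by Lemma~\ref{Lem-Simple}. By \eqref{Eq-Mitosis}, the operators $x_n=\pi(d_nb_0d_n^{-1})$ then converge weakly to $\pi(b_0)$ along $\omega$. They have the same $2$-norm as $\pi(b_0)$. So they converge weakly in $L^2(\M,\tau)$, and hence in $2$-norm. Since $\pi(s_n)$ commutes with $x_n$, we get
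$$\|\pi(s_nb_0s_n)-\pi(b_0)\|_2\leq2\|x_n-\pi(b_0)\|_2\longrightarrow0.$$
Every $g\in G$ commutes with $s_nb_0s_n$ for large $n$. So $\pi(b_0)$ is central. It is thus a non-zero scalar of finite $2$-norm, contrary to $\tau(1)=\infty$.

\step{Second} Let $H$ be a subgroup of some $G_m$, and let $C$ be a left coset of a closed subgroup of $H$. Then
\begin{equation}\label{Eq-Contraction}
\|\pi(E_C(b))\|_2\leq\|\pi(b)\|_2\qquad\text{for all }b\in\nn_H.
\end{equation}
Consequently, $E_C$ induces an idempotent contraction, that is, an orthogonal projection $P_C$, on the closure $\HH_H$ of $\pi(\nn_H)$ in $L^2(\M,\tau)$.

Indeed, suppose first that $H=G_m$ and that $C=N$ is a normal subgroup of finite index. Then $N$ is the kernel of a homomorphism $\varphi$ from $G_m$ to a finite subgroup of $G$. With $w_n$ as in Lemma~\ref{Lem-Twist}, the operators $\pi(w_nbw_n^{-1})$ converge weakly along $\omega$ to $\pi(m_{\theta\circ\varphi}(b))$. By lower semi-continuity, $m_{\theta\circ\varphi}$ does not increase $\|\pi(\cdot)\|_2$. The same is then true of $m_{\psi_k}$, where
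$$\psi_k=\Big(\frac{1+\theta\circ\varphi}{2}\Big)^k.$$
By the first step, $\psi_k$ converges pointwise to the indicator function of $N$. This proves \eqref{Eq-Contraction} for $N$, and hence for its cosets.

The projections attached to distinct cosets of $N$ have product zero, so any sum of them is a contraction. Hence \eqref{Eq-Contraction} holds for every subgroup of finite index in $G_m$.

Finally, let $L$ be a closed subgroup of an arbitrary $H\subset G_m$. Then $L$ is the decreasing intersection of subgroups $H\cap LN$, with $N$ normal of finite index in $G_m$. On $C^*(H)$, we have $E_{H\cap LN}=E_{LN}$. Passing to the limit gives \eqref{Eq-Contraction} for $L$, and hence for its cosets.

\medskip
Let us say that a group $K$ has \textbf{property (D)} if the following holds: for every active subgroup $H$ of some $G_m$ and every continuous homomorphism $q:H\to K$, the kernel of $q$ is active. Here $K$ has its own profinite topology. We are going to show that every $G_n$ has property (D).

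\step{Third} Property (D) passes to subgroups, to finite direct products, and from a subgroup of finite index to the whole group.

Indeed, the assertion about subgroups holds because inclusions are continuous. For a product, we treat one coordinate after the other. Let $K_0$ have finite index in $K$, let $q:H\to K$ be as above, and put $L=q^{-1}(K_0)$. For $b\in\nn_H$, we have
$$b=\sum_{xL\in H/L}xE_L(x^{-1}b),$$
and $E_L(x^{-1}b)\in\nn_L$ by the second step. So $L$ is active, and we can apply property (D) of $K_0$ to the continuous map $q:L\to K_0$.

\step{Fourth} A free group $F$ of finite rank has property (D).

Indeed, let $H$ be active and $q:H\to F$ continuous, and suppose that $\ker q$ is not active. Let $\rho$ be the representation of $C^*(H)$ on $\HH_H$ by left multiplication. As $H$ is active, there is $b\in\nn_H$ with $\|\rho(b)\|=1$. Approximate $b$ by an element of $\CC[H]$ and apply Lemma~\ref{Lem-Folner}. We obtain $F$-sets $X_1,\dots,X_k$ and vectors $\xi_i$ such that the functions $\psi_i(h)=\langle q(h)\xi_i\mid\xi_i\rangle$ satisfy
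$$\|b-m_{\psi_i}(b)\|<1\qquad(1\leq i\leq k).$$

For $x,y\in X_i$, let $C_i(x,y)=\{h\in H\mid q(h)x=y\}$. By Hall's theorem, this set is empty or a left coset of a closed subgroup. So the projections $P_{C_i(x,y)}$ are defined. They all commute, as they come from pointwise multiplications. Put
$$P_i=\sup_{x,y\in X_i}P_{C_i(x,y)}.$$
For a fixed $i$, the sets $C_i(x,y)$ are permuted by left and right translations. So $P_i\HH_H$ is invariant under left and right multiplication by $\pi(C^*(H))$. In particular, $P_i$ commutes with $\rho$.

Since $\xi_i$ has finite support, $m_{\psi_i}$ is a finite linear combination of the maps $E_{C_i(x,y)}$. So $\pi(m_{\psi_i}(b))\in P_i\HH_H$. By right invariance, the range of $\rho(m_{\psi_i}(b))$ lies in $P_i\HH_H$. Therefore
\begin{equation}\label{Eq-Small}
\|(1-P_i)\rho(b)\|=\|(1-P_i)\rho(b-m_{\psi_i}(b))\|<1.
\end{equation}

On the other hand, $F$ acts freely on $X_1\times\dots\times X_k$. So every set $C=\bigcap_iC_i(x_i,y_i)$ is empty or a coset of $\ker q$. As $\ker q$ is not active, $P_C=0$. Hence $P_1\cdots P_k=0$. The commuting projections $1-P_i$ thus have supremum $1$, and so
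$$\|\rho(b)\|=\max_i\|(1-P_i)\rho(b)\|.$$
This contradicts \eqref{Eq-Small}.

\medskip
By the third and fourth steps, finitely generated virtually free groups have property (D).

\step{Fifth} If a finitely generated residually finite group $K$ has property (D), then so does $K^\sharp$.

Indeed, let $D=\{e\}^\sharp=\langle s\rangle*\langle d\rangle$, and let $K^\flat$ be the kernel of $K^\sharp\to D$. The group $D$ acts on $Y=\RR\setminus\QQ$ by $s(y)=2-y$ and $d(y)=2y$. Send $(k,k')\in K\times K$ to the function on $Y$ equal to $k$ on $(0,1)$, to $k'$ on $(1,2)$ and to $e$ elsewhere, and send $s,d$ to themselves. The defining relations are respected, so we get a homomorphism
$$\Psi:K^\sharp\to K^Y\rtimes D.$$
It is injective on $K\wr\ZZ/2$, so $\ker\Psi$ acts freely on $T_K$. The group $K^\flat$ is the normal closure of $K\times K$, so $\Psi$ maps its elements to step functions with finitely many pieces. Evaluation at $y\in Y$ gives a homomorphism $\ev_y:K^\flat\to K$, which is natural in $K$.

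Let $H$ be active and $q:H\to K^\sharp$ continuous. As $D$ is virtually free, $q^{-1}(K^\flat)$ is active. By Lemma~\ref{Lem-Active}, it contains a finitely generated active subgroup $H_1$. Only finitely many distinct homomorphisms $\ev_y\circ q:H_1\to K$ occur.

We claim that each of them is continuous. Let $Q$ be a finite quotient of $K$, and let $\Lambda\subset Q^\flat$ be the image of $H_1$ in $Q^\sharp$. The kernel of $\ev_y:\Lambda\to Q$ is finitely generated, so it is closed in the virtually free group $Q^\sharp$. Its preimage in $H_1$ is closed and of finite index, hence open. By naturality, this preimage is the kernel of $H_1\to K\to Q$, which proves the claim.

Finite powers of $K$ have property (D). So $H_1\cap\ker(\Psi\circ q)$ is active, and contains a finitely generated active subgroup $H_2$. By Lemma~\ref{Lem-Sharp}(iii), $q(H_2)$ injects into $Q^\sharp$ for some finite quotient $Q$. As $Q^\sharp$ has property (D), the kernel of $H_2\to Q^\sharp$ is active. This kernel is contained in $\ker q$, so $\ker q$ is active.

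\step{Sixth} The trace $\tau$ is finite, and the character of $\pi$ is $1_G$ or $\delta_e$.

Indeed, $G_1$ has property (D), and $G_{n+1}$ contains a finite power of $K_n\subset G_n^\sharp$ with finite index. By induction, every $G_n$ has property (D). Applying this to the identity map of the active group $G_{m_0}$, we find that $\{e\}$ is active. This contradicts the assumption $\tau(1)=\infty$.

So $\tau$ is finite, and we normalize it by $\tau(1)=1$. Since $\iota_n(g)$ is conjugate to $g$, we have $\tau(\pi(g))=\theta(g)$. By \eqref{Eq-Mitosis},
$$\theta(g)=\lim_\omega\tau\big(\pi(g)\pi(\iota_n(g))\big)=\theta(g)^2.$$
Hence $\theta$ is the indicator function of a normal subgroup. By Lemma~\ref{Lem-Simple}, $\theta=1_G$ or $\theta=\delta_e$. Both are characters, since the non trivial conjugacy classes of an infinite simple group are infinite. As $G$ contains the free group $G_1$, Theorem~\ref{Theo-Example} is proved. \qed

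\end{document}
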